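\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\C{{\mathbb C}}
\newcommand\KK{{\mathbb K}}
\newcommand\DD{{\mathbb D}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cD{{\mathcal D}}
\newcommand\p{\partial}
\newcommand\ddb{\partial\bar\partial}
\newcommand\e{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Orthogonal bisectional curvature and curvature decay]{K\"ahler manifolds with nonnegative orthogonal bisectional curvature and faster than linear curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

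\begin{abstract}
Let $M^n$ be a complete noncompact K\"ahler manifold whose Ricci curvature and orthogonal bisectional curvature are nonnegative. We show that $M$ is covered by $\C^n$ if its scalar curvature decays on average like $r^{-\theta}$ for some $\theta>1$, and more generally if the K\"ahler-Ricci flow exists for all positive time with uniformly bounded curvature. The holomorphic sectional curvature may change sign, and nothing is assumed about volume growth. For quadratic decay, a hypothesis at one point suffices and the curvature may be unbounded.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete noncompact K\"ahler manifold with scalar curvature $R$, and let $k(x,r)$ be the average of $R$ over the ball $B(x,r)$. Consider the decay condition
\begin{equation}\label{decay}
k(x,r)\le C(1+r)^{-\theta}\qquad\text{for all }x\in M,\ r>0.
\end{equation}
In their work on Yau's uniformization conjecture, Chau and Tam \cite{CT1} obtained the following.

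\begin{thm}[Chau--Tam]\label{old}
If $g$ has bounded nonnegative bisectional curvature and \eqref{decay} holds with $\theta=2$, then the universal cover of $M$ is biholomorphic to $\C^n$.
\end{thm}

For $\theta=1$ they later showed that the cover is a pseudoconvex domain in $\C^n$ \cite{CT2}. Liu \cite{L2} proved the conjecture for maximal volume growth, and Datar, Pingali and Seshadri \cite{DPS} proved it for surfaces of positive sectional curvature. A recent preprint of OpenAI \cite{OA} proves it for positive bisectional curvature with no further hypothesis.

Much less is known under the weaker condition
\begin{equation}\label{N}
\Ric\ge0,\qquad R(X,\bar X,Y,\bar Y)\ge0\ \text{ whenever }g(X,\bar Y)=0.\tag{N}
\end{equation}
It allows negative holomorphic sectional curvature \cite{NZ}. Thus neither the Harnack inequality used in \cite{CT1,OA} nor the three circle theorem used in \cite{L2} is available. Ni and Niu \cite{NN} proved a gap theorem under \eqref{N}. Lee and Tam \cite{LT} showed that \eqref{N} and maximal volume growth make $M$ a pseudoconvex domain in $\C^n$. We weaken both the curvature condition and the decay rate in Theorem \ref{old}.

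\begin{thm}\label{static}
If $(M^n,g)$ satisfies \eqref{N}, and \eqref{decay} holds for some $\theta>1$, then the universal cover of $M$ is biholomorphic to $\C^n$.
\end{thm}

This is a consequence of our main result, which concerns the K\"ahler-Ricci flow
\begin{equation}\label{flow}
\frac{\p}{\p t}g_{i\bar j}=-R_{i\bar j}.
\end{equation}

\begin{thm}\label{main}
Let $g(t)$, $0\le t<\infty$, be a complete solution of \eqref{flow} on $M^n$ whose curvature is bounded on $M\times[0,\infty)$. If $g(0)$ satisfies \eqref{N}, then the universal cover of $M$ is biholomorphic to $\C^n$.
\end{thm}

Theorem 1.4 of \cite{CT1} assumes nonnegative bisectional curvature, and a solution of the normalized or unnormalized flow defined for all real $t$. Both of its cases are contained in Theorem \ref{main}. One case of our proof rests on the next statement, in which no curvature bound is assumed.

\begin{thm}\label{slow}
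Suppose $(M^n,g)$ satisfies \eqref{N} and, at one point $p$,
\begin{equation}\label{log}
\int_0^r\tau k(p,\tau)\,d\tau\le C\log r\qquad(r\ge2).
\end{equation}
Then the universal cover of $M$ has maximal volume growth and is biholomorphic to $\C^n$.
\end{thm}

\begin{rem}
Theorem \ref{static} covers collapsed metrics whose bisectional curvature changes sign. For a $U(n)$-invariant metric $dr^2+(bb')^2\eta^2+b^2g_{FS}$, $n\ge2$, only the radial holomorphic sectional curvature involves $b'''$. Start with a positively curved metric with $b\asymp r^{\theta/2}$, $1<\theta<2$. A compactly supported $C^2$-small change of $b$ makes that curvature slightly negative somewhere and keeps \eqref{N}; compare \cite{NN,NZ}. The volume grows like $r^{n\theta}$.

Neither half of \eqref{N} can be omitted from Theorem \ref{static}, as the Eguchi--Hanson metric and the scalar flat product of $\mathbb P^1$ with a disc show. We do not settle the range $0<\theta\le1$, or the classification under \eqref{N} alone.
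\end{rem}

The proof of Theorem \ref{main} divides according to the growth of
\[
s(t)=\int_0^tR(p,\tau)\,d\tau=\log\frac{\det g(p,0)}{\det g(p,t)}.
\]
Sections 2--4 treat the case where $s(t)/\log t$ is unbounded. In Section 2 we show that compact sets shrink exponentially in $s$. This parameter and an estimate of this kind also appear in \cite{OA}. Our proof uses the heat flow of $(1,1)$-forms developed by Ni and Tam \cite{NT1}. The contraction need not be uniform in time, so results on uniformly attracting basins such as \cite{BV} do not apply. Instead, Section 3 puts an algebraic structure on a dense open subset of $M$, in the spirit of Mok \cite{M} and Demailly \cite{D2}. Section 4 extracts global coordinates from a limit of the charts over a valued field. The other case reduces to Theorem \ref{slow}, which is proved in Section 5.

We write $\Delta=g^{i\bar j}\p_i\p_{\bar j}$ and $\ddb u=(u_{i\bar j})$, and we identify Hermitian tensors with $(1,1)$-forms. The Euclidean ball of radius $r$ about $0\in\C^n$ is $D(r)$.

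\begin{rem}\label{reduction}
Condition \eqref{N} passes to covers and to de Rham factors. It is preserved by complete solutions of \eqref{flow} with bounded curvature; see \cite{Ch,Wi} and \cite[\S2]{LT}. It also gives $|Rm|\le C_nR$. Indeed, the holomorphic sectional curvatures of a unitary frame satisfy $H_i\le R_{i\bar i}\le R$ and $H_i+H_j\ge0$ for $i\ne j$ \cite[\S2]{NN}. A simply connected noncompact factor of dimension one is $\C$, since it has no nonconstant bounded harmonic function. So only nonflat irreducible factors of dimension at least two will need attention.
\end{rem}

\section{Shrinking charts}

In Sections 2--4, $g(t)$ is as in Theorem \ref{main}, $n\ge2$, and $M$ is simply connected and noncompact. We assume that $g=g(0)$ is irreducible, that each covariant derivative of the curvature is bounded on $M\times[0,\infty)$, and that
\begin{equation}\label{fast}
\limsup_{t\to\infty}s(t)/\log t=\infty .
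\end{equation}
Unmarked geometric quantities refer to $g$, and $B=B(p,1)$. Note that $g(t)$ is nonincreasing in $t$.

By \cite{TY}, see \cite[Proposition 2.1]{CT1}, for all $x$ and $t$ there is a local biholomorphism $\Phi_{x,t}:D(1)\to M$ sending $0$ to $x$, such that $\Phi_{x,t}^*g(t)$ is uniformly equivalent to the Euclidean metric and is a fixed multiple of it at $0$.

Let $P_a$ be the heat semigroup of the fixed metric $g$, acting on bounded functions and on bounded $(1,1)$-forms. It commutes with $\tr$ and $\ddb$, and it preserves nonnegative forms \cite[Theorem 2.1]{NN}. Put
\[
e_t=\tr_gg(t)\le n,\qquad v_t=\int_0^1P_ae_t\,da.
\]
Since $g(t)$ is closed, we have
\begin{equation}\label{heat}
P_1g(t)=g(t)+\ddb v_t,\qquad 0\le v_t\le n.
\end{equation}

\begin{lem}\label{positive}
For each compact set $K$ there is $c>0$ such that every bounded form $\eta\ge0$ satisfies $P_1\eta\ge c\left(\int_K\tr\eta\right)g$ on $K$.
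\end{lem}
\begin{proof}
Apply the heat kernel on forms to a nonzero form $\eta_y\ge0$ at a point $y$. The result is a nonnegative solution of the heat equation with positive trace. Its null space is parallel by \cite[Proposition 2.1]{NN}, and hence is zero by irreducibility. By compactness, its value at time $1$ is at least $c(\tr\eta_y)g$ on $K$, uniformly in $y\in K$ and $\eta_y$. Now integrate in $y$.
\end{proof}

\begin{lem}\label{schwarz}
Let $v$ be smooth with $v\le v(p)+L$. Suppose that $Ag(t)+\ddb v$ is nonnegative on $M$ and is at least $cg$ on $B$, where $A,c>0$. Then $s(t)\le C(L+1)$, where $C$ depends on $A$ and $c$ but not on $t$, $L$ or $v$.
\end{lem}
\begin{proof}
Fix coordinates $x$ centered at $p$. Let $\ell\le0$ be supported in $B$ and equal to $\log|x|^2$ near $p$, with $\ddb\ell\ge-Cg$. Let $\gamma(\zeta)=\Phi_{p,t}(\zeta w)$, where $|w|=1$. For a small $\e=\e(c)$, the function
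\[
(v+\e\ell)\circ\gamma+C|\zeta|^2-\e\log|\zeta|^2
\]
is subharmonic on the unit disc. The maximum principle gives $\e\log|\gamma'(0)|_g^2\le L+C$. Thus $g\le e^{C(L+1)}g(t)$ at $p$.
\end{proof}

\begin{prop}\label{shrink}\
\begin{enumerate}
\item[(i)] $g(t)\to0$ locally uniformly as $t\to\infty$.
\item[(ii)] The injectivity radius of $g(t)$ has a positive lower bound on $M\times[0,\infty)$. After shrinking by a fixed factor, all the charts $\Phi_{x,t}$ are injective.
\item[(iii)] For each compact $K$ there are $c,C>0$ such that $|\Phi_{p,t}^{-1}|\le Ce^{-cs(t)}$ on $K$ for all large $t$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $K\supset B$ be compact. If $\int_Ke_t$ did not decrease to zero, then \eqref{heat} and the two lemmas would bound $s(t)$, contrary to \eqref{fast}. The Chern--Lu inequality gives $\Delta e_t\ge-Ce_t^2\ge-Cne_t$. So (i) follows from the mean value inequality.

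(ii) Let $l>0$ be less than the conjugate radius of every $g(t)$. Suppose $\gamma$ is a geodesic loop of $g(t)$ at $x$ of length less than $l$. For $\tau\ge t$ its $g(\tau)$-length is still less than $l$, so it lifts through the exponential map of $g(\tau)$ to a path starting at $0\in T_xM$. The end point is a preimage of $x$ and depends continuously on $\tau$. Hence the set of $\tau$ for which the lift is closed is open and closed in $[t,\infty)$. It does not contain $t$, so it is empty.

On the other hand, by (i), all loops in a fixed smooth null homotopy of $\gamma$ are shorter than $l$ when $\tau$ is large. The lift is then closed, a contradiction. This bounds the injectivity radius. Two points near the center of a chart with the same image would give a short geodesic loop, so the second assertion follows.

(iii) Put $z=\Phi_{p,t}^{-1}$. Fix a cutoff $\chi$ on $D(1)$ which equals $1$ on $D(1/2)$. For $0<\e<1$ let
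\[
\psi=\chi(z)\log\frac{|z|^2+\e}{2}\le0,\qquad \eta=Ag(t)+\ddb\psi .
\]
Here $A$ is chosen, independently of $t$ and $\e$, so that $\eta\ge0$. As $\e\to0$, $\eta$ tends to a closed positive current with a fixed positive Lelong number at $p$. Hence $\int_B\tr\eta\ge c$ for small $\e$, with $c$ independent of $t$.

Now $P_1\eta=Ag(t)+\ddb(Av_t+P_1\psi)$. The two lemmas give $s(t)\le C+CP_1(-\psi)(p)$. For $y\in K$, the Li--Yau inequality \cite{LY} and $\Delta\psi\ge-An$ give
\[
P_1(-\psi)(p)\le C_KP_2(-\psi)(y)\le C_K(-\psi(y)+2An).
\]
By (i), $\chi(z)=1$ on $K$ for large $t$. Let $\e\to0$.
\end{proof}

Let $t_j$ be the first time at which $s=j$. Put
\[
\Phi_j=\Phi_{p,t_j},\qquad z_j=\Phi_j^{-1},\qquad \Omega_j=\{|z_j|<j^{-2}\}.
\]
Every compact set lies in $\Omega_j$ for large $j$. We fix $c_0>0$ such that $|z_j|\le e^{-4c_0j}$ on $B$ for large $j$. Since the curvature is bounded, $d_g\le d_{g(t)}+Ct$ by \cite[\S17]{H}. So $\Vol\Omega_j\le C(1+t_j)^{2n}$, and \eqref{fast} gives an infinite set $I$ with
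\begin{equation}\label{volume}
\Vol\Omega_j\le e^{o(j)}\qquad(j\in I).
\end{equation}

\begin{lem}\label{form}
There is a nowhere vanishing holomorphic $n$-form $\sigma$ on $M$ such that, for large $j$,
\[
C^{-1}e^{j/2}\le|\sigma/dz_j^1\wedge\dots\wedge dz_j^n|\le Ce^{j/2}\qquad\text{on }\Omega_j.
\]
\end{lem}
\begin{proof}
After rotating the charts, the forms $\sigma_j=e^{j/2}dz_j^1\wedge\dots\wedge dz_j^n$ all agree at $p$. Since $g(t)$ decreases, there is $r_1>0$ such that $z_i\circ\Phi_j$ maps $D(r_1)$ into $D(1)$ whenever $i\ge j$. Hence $|z_i|\le C|z_j|$ and $|\sigma_{j+1}/\sigma_j-1|\le C|z_j|$ where $|z_j|<r_1/2$. By Proposition \ref{shrink}(iii), $\sigma_j$ converges to a nowhere vanishing form $\sigma$.

It remains to bound $\sum_{i\ge j}|z_i|$ on $\Omega_j$. Each term is at most $Cj^{-2}$, which disposes of $i\le j^2$. The map $z_j$ is bounded on $B$, and its Jacobian at $p$ is of size $e^{-j/2}$. So $z_j(B)\supset D(e^{-Cj})$, and $|z_i\circ\Phi_j|\le e^{-4c_0i}$ on this ball. Hadamard's three circle theorem gives $|z_i|\le e^{-ci/j}$ on $\Omega_j$. The sum of these bounds over $i>j^2$ tends to zero.
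\end{proof}

Put $u_t=\log|\sigma|^2_{g(t)}$, $u=u_0$ and $\Psi_t=\int_0^tu_\tau\,d\tau$. Then $\ddb u_t=\Ric(g(t))\ge0$ and $u\le u_t\le u+Ct$. Therefore
\begin{equation}\label{weights}
u\le j+C\ \text{ on }\Omega_j,\qquad \ddb\Psi_t=g-g(t),\qquad \Psi_t\le tu+Ct^2 .
\end{equation}
Writing $|\sigma|^2$ for the measure defined by $\sigma$, we have $dV=e^{-u}|\sigma|^2$.

\section{Holomorphic functions}

Let $\cA$ be the ring of holomorphic functions $h$ on $M$ for which there are $C,N$ with
\begin{equation}\label{growth}
|h|\le e^{Cj}\quad\text{on }\{|z_j|<j^{-N}\}\text{ for all large }j.
\end{equation}
For $h\in\cA^n$, the function $J(h)=dh_1\wedge\dots\wedge dh_n/\sigma$ belongs to $\cA$. If a function satisfies the bound \eqref{growth} for a given $j$ and vanishes to order $m$ at $p$, then the Schwarz lemma gives
\begin{equation}\label{order}
|h|\le e^{Cj}(j^N|z_j|)^m .
\end{equation}
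Applying this on $B$, we see that a nonzero $h\in\cA$ has order at most $C/(4c_0)$ at $p$. So the functions with a given $C$ span a finite dimensional space.

\begin{lem}\label{poles}\
\begin{enumerate}
\item[(i)] $\cA$ separates points and gives local coordinates at every point.
\item[(ii)] Let $\gamma:\{0<|\zeta|<3\}\to M$ be holomorphic. If $h\circ\gamma$ is bounded near $0$ for every $h\in\cA$, then $\gamma(\zeta)$ stays in a compact set as $\zeta\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
A holomorphic function in $L^2(e^{-N\Psi_t}dV)$ belongs to $\cA$, by \eqref{weights} and $dV\ge dV_{g(t_j)}$. By Proposition \ref{shrink}(ii) there are functions $\ell_x\le0$, supported in $B(x,1)$ and with a pole at $x$ like that of $\ell$ in Lemma \ref{schwarz}, such that $\ddb\ell_x\ge-Cg$ uniformly in $x$. Given a finite set $S$, take $t$ so large that $\ddb\Psi_t\ge g/2$ on the unit balls about its points. Since $\Ric\ge0$, the $L^2$ estimate for $\bar\p$ \cite{D1} applies with the weight
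\[
N\Psi_t+(n+1)\sum_{x\in S}\ell_x
\]
when $N$ is large. It allows us to prescribe $1$-jets on $S$, which proves (i). If the unit balls are disjoint, then $N$ can be chosen independently of $S$.

Suppose (ii) fails. Let $x_0=\gamma(1)$. For any $m$ we can find $\zeta_1,\dots,\zeta_m$ with $0<|\zeta_i|<1/2$ such that the unit balls about $x_0,\gamma(\zeta_1),\dots,\gamma(\zeta_m)$ are disjoint. Choose $t$ accordingly.

Fix a coordinate ball $\Omega_j$, independent of $m$, which contains the closures of $B(x_0,1)$ and $\gamma(\{1/2<|\zeta|<2\})$. Since $0\le\ddb\Psi_t\le g$, the $\ddb$-lemma on a larger ball gives $N\Psi_t=\phi_m+2\re F_m$ on $\Omega_j$, with $F_m$ holomorphic and $|\phi_m|\le C$ independently of $m$. Cut off $e^{F_m}$ near $x_0$ and solve $\bar\p$. We obtain $h_m\in\cA$ with
\[
h_m(x_0)=e^{F_m(x_0)},\qquad h_m(\gamma(\zeta_i))=0,\qquad\int_M|h_m|^2e^{-N\Psi_t}dV\le C.
\]
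The functions $(h_me^{-F_m})\circ\gamma$ are uniformly bounded on $\{1/2<|\zeta|<2\}$ and equal $1$ at $\zeta=1$. Along a subsequence they converge to a nonzero function, so their winding numbers on a suitable circle are bounded. The winding number of $e^{F_m\circ\gamma}$ is zero. But $h_m\circ\gamma$ extends across $0$ and has at least $m$ zeros inside the circle. This is a contradiction.
\end{proof}

Fix $f\in\cA^n$ with $f(p)=0$ such that $J=J(f)$ does not vanish at $p$.

\begin{lem}\label{paths}
There are $\delta>0$ and polynomials $a_j$ on $\C^n$, lying in a compact set of nonzero polynomials of bounded degree, with the following property. For large $j$, any path which starts in $B$ and along which
\[
|f|\le e^{\delta j},\qquad |a_j(f)|\ge e^{-\delta j}
\]
stays in $\Omega_j$.
\end{lem}
\begin{proof}
Let $\zeta$ be a component of $z_j$, and let $\|q\|$ denote the largest modulus of a coefficient of a polynomial $q$. By counting dimensions, there is
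\[
Q=\sum_{l=0}^dq_l(f)\zeta^l,\qquad \deg q_l\le d,\qquad\max_l\|q_l\|=1,
\]
which vanishes at $p$ to order at least $c_nd^{1+1/n}$. By \eqref{order} we can fix $d$ so that $|Q|\le e^{-4c_0dj}$ on $\{|z_j|\le e^{-c_0j}\}$ for large $j$.

The functions $x\mapsto j^{-1}\log\|q_l\|-lx$ have distinct integer slopes. So at some $x\in[2c_0,3c_0]$ one of them, of index $l$ say, exceeds all the others by at least $\kappa=c_0/(2d+2)$. Its value there is at least $-3c_0d$. Suppose that at some point
\[
|z_j|\le e^{-c_0j},\quad |\zeta|=e^{-xj},\quad |f|\le e^{\delta j},\quad |q_l(f)|\ge e^{-\kappa j/2}\|q_l\| .
\]
If $d\delta<\kappa/2$, the $l$-th term of $Q$ dominates there. Then $|Q|\ge\frac12e^{-(3c_0d+\kappa/2)j}$, which is impossible.

Do this for each component $z_j^i$, obtaining a number $x_i$ and a polynomial $q_l/\|q_l\|$. Let $a_j$ be the product of these $n$ polynomials. If $(nd+1)\delta<\kappa/2$, a path as in the statement cannot meet the boundary of the polydisc $\{|z_j^i|<e^{-x_ij}\}$. This polydisc contains $B$ and lies in $\Omega_j$.
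\end{proof}

Shrinking $I$, we may assume that $a_j\to a\ne0$ along $I$.

\begin{prop}\label{affine}
There is a polynomial $b\ne0$ such that $J$ has no zero on $U=\{(ab)(f)\ne0\}$, and $f:U\to\{ab\ne0\}$ is a finite covering. Thus $U$ is a smooth affine variety. The elements of $\cA$ are regular on $U$ and generate its function field.
\end{prop}
\begin{proof}
We use Siegel's counting argument. Let $h\in\cA$. Some nonzero polynomial of degree at most $d$ in $f$ and less than $d_0$ in $h$ vanishes at $p$ to order $(d_0^{1/n}-o(1))d$ as $d\to\infty$. It satisfies \eqref{growth} with constant $C_fd+C_hd_0$. If $4c_0d_0^{1/n}>C_f$, it is identically zero on $M$ for large $d$. So every $h\in\cA$ is algebraic over $\C(f)$ of degree less than a fixed $d_0$. In particular $J$ divides $b(f)$ in $\cA$ for some polynomial $b\neq0$.

Now $U$ is connected, and $f$ is a local biholomorphism on it. Consider a path in $\{ab\ne0\}$ and a partial lift of it to $U$. Precede the lift by a path in $U$ starting in $B$. By Lemma \ref{paths}, the lift stays in one relatively compact set $\Omega_j$, so it can be continued. Hence $f$ is a covering. It has fewer than $d_0$ sheets, because some element of $\cA$ separates any given finite set.

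By the Riemann existence theorem $U$ is affine. A holomorphic function on $U$ which is algebraic is regular. Finally, an element separating a fibre generates the function field over $\C(f)$.
\end{proof}

The next proposition is where \eqref{volume} is used.

\begin{prop}\label{logjac}
There is $C_0$ with the following property. For each integer $m\ge1$ there are finitely many $b_i\in\cA$ satisfying \eqref{growth} with constant $(m+C_0)/2$, and finitely many $n$-tuples $h^\nu$ of nonzero elements of $\cA$, such that on a dense open set
\begin{equation}\label{lj}
|J|^2\le C_m\sum_i|b_i|^2\cdot\max_\nu\left|\frac{J(h^\nu)}{h_1^\nu\cdots h^\nu_n}\right|^{2m}.
\end{equation}
\end{prop}
\begin{proof}
Consider the holomorphic functions which are square integrable for the measure $e^{-mu}(1+|f|^2)^{-n-1}|\sigma|^2$. By \eqref{weights} they satisfy \eqref{growth} with constant $(m+C)/2$, where $C$ is independent of $m$. So they form a finite dimensional space. Let $K_m$ be its Bergman kernel on the diagonal.

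Let $x\in U$. The extension theorem of Ohsawa \cite{O}, applied to the point $x$ in the Stein manifolds $\Omega_j$, gives in the limit a holomorphic $h$ on $M$ with $h(x)=J(x)$ and
\[
\int_M|h|^2e^{-mu}(1+|f-f(x)|^2)^{-n-1}|\sigma|^2\le C_ne^{-mu(x)} .
\]
Write $K_m(1+|f|^2)^{n+1}=\sum|b_i|^2$. The $b_i$ have the required growth. Since $1+|f-f(x)|^2\le2(1+|f|^2)(1+|f(x)|^2)$, we have on $U$
\[
\beta:=\Big(\sum|b_i|^2/|J|^2\Big)^{1/m}\ge ce^u,\qquad\text{so}\qquad \beta^{-1}|\sigma|^2\le C\,dV.
\]

By Hironaka's theorem, $U$ has a smooth projective compactification with normal crossing boundary on which the rational map $[b_1:b_2:\cdots]$ is regular. Near each of its points there are local coordinates $y_i$, which are rational functions, such that
\[
\beta^{-1}|\sigma|^2\asymp\prod|y_i|^{2e_i}\,|d\log y_1\wedge\dots\wedge d\log y_n|^2 .
\]
Here $e_i=1$ unless $\{y_i=0\}$ lies in the boundary. We claim that all $e_i\ge0$. Granting this, cover the compactification by finitely many such neighborhoods and write each $y_i$ as a quotient of elements of $\cA$. Expanding the wedge products gives \eqref{lj}.

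Suppose $e_1<0$. At a general point of $\{y_1=0\}$, take a closed coordinate polydisc which meets the boundary only in $\{y_1=0\}$, and scale it to have unit radius. For some $N$, the functions $y_1^Na_j(f)$, $j\in I$, are holomorphic near it. They converge to $y_1^l$ times a nowhere vanishing function, for some $l\ge0$. By Weierstrass preparation,
\[
|a_j(f)|\ge c\prod_{i=1}^l|y_1-\rho_{ij}(y_2,\dots,y_n)|.
\]
So for each $(y_2,\dots,y_n)$ we have $|a_j(f)|\ge c'|y_1|^l$ on at least half of the rays $\arg y_1=\text{const}$. Also $|f|\le C|y_1|^{-C}$, and $\{|y_1|=1\}$ is joined to $B$ within a fixed compact subset of $U$.

By Lemma \ref{paths} there is $\delta'>0$ such that, for large $j\in I$, the parts $e^{-\delta'j}\le|y_1|\le1$ of these rays lie in $\Omega_j$. Integrating $\beta^{-1}|\sigma|^2$ over them gives $\Vol\Omega_j\ge ce^{2|e_1|\delta'j}$. This contradicts \eqref{volume}.
\end{proof}

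\section{Limit coordinates}

Fix a nonprincipal ultrafilter on the positive integers. For a complex sequence $a=(a_j)$ put $|a|=\lim|a_j|^{1/j}$, the limit being taken along it. The sequences with $|a|<\infty$, modulo those with $|a|=0$, form Robinson's field $\KK$. It is algebraically closed and spherically complete, and its absolute value is trivial on $\C$. Consequently \cite{K,TW} it is a field of Hahn series
\[
\sum_{q\in\mathbb R}c_q\tau^q,\qquad |\tau^q|=e^{-q},
\]
with coefficients in an algebraically closed field $\Bbbk\supset\C$.

Below, $\vartheta$ denotes either $\tau\,d/d\tau$ or a $\C$-derivation of $\Bbbk$ acting on the coefficients. Each $\vartheta$ satisfies $|\vartheta a|\le|a|$. The only elements killed by all of them are the complex numbers.

For $F=\sum a_\alpha z^\alpha\in\KK[[z]]$ and $0<\rho\le1$, put $\|F\|_\rho=\sup|a_\alpha|\rho^{|\alpha|}$ and $\|F\|=\|F\|_1$. Let $\cB=\{\|F\|<\infty\}$. Its elements converge on the polydisc $\DD=\{z\in\KK^n:|z^i|<1\}$. For $\rho<1$, the ring $\cB$ lies in the Tate algebra $T_\rho$ of series with $|a_\alpha|\rho^{|\alpha|}\to0$. This is a unique factorization domain on which $\|\cdot\|_\rho$ is multiplicative \cite[Chapter 5]{BGR}. Letting $\rho\to1$ shows that $\|\cdot\|$ is multiplicative on $\cB$.

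For $h\in\cA$, the Taylor coefficients of the functions $h\circ\Phi_j$ define a series $\hat h\in\cB$. By Cauchy's estimates and \eqref{order},
\begin{equation}\label{transfer}
\|\hat h\|_\rho=\lim\Big(\sup_{|z^i|\le\rho^j}|h\circ\Phi_j|\Big)^{1/j},\qquad \hat h(w)=\big(h(\Phi_j(w_j))\big)_j
\end{equation}
for $\rho<1$ and $w\in\DD$. In the same way $\sigma$ gives a form $\hat\sigma\,dz^1\wedge\dots\wedge dz^n$. By Lemma \ref{form}, $\hat\sigma$ is a unit of $\cB$ of norm $e^{1/2}$. For $h\in\cA^n$, the Jacobian determinant of $\hat h$ is $\Jac\hat h=\hat\sigma\,\widehat{J(h)}$.

In particular $\hat f$ is a system of formal coordinates, and we identify $\KK[[z]]$ with $\KK[[f]]$. Under this identification, $\hat h$ is the ordinary Taylor series of $h$ in the coordinates $f$. Thus $\hat h\in\C[[f]]$.

Clear the denominators in \eqref{lj}, apply \eqref{transfer}, and let $\rho\to1$. We get
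\[
\|\hat J\|^2\le e^{C_0}\max_\nu\left(\frac{\|\Jac\hat h^\nu\|}{\|\hat h_1^\nu\|\cdots\|\hat h_n^\nu\|}\right)^{2m}.
\]
Since $m$ is arbitrary,
\begin{equation}\label{sharp}
\sup_{h}\frac{\|\Jac\hat h\|}{\|\hat h_1\|\cdots\|\hat h_n\|}\ge1,
\end{equation}
where $h$ runs over $n$-tuples of nonzero elements of $\cA$.

\begin{lem}\label{coprime}
The series $\Jac\hat h$, $h\in\cA^n$, have no common prime factor in $T_\rho$.
\end{lem}
\begin{proof}
Suppose there is one, and let $v$ be the order of vanishing along it. It restricts to a valuation of the function field of $U$, with $v\ge0$ on $\cA$ and $v(J(h))>0$ for all $h$. The center of $v$ on a smooth compactification of $U$ is disjoint from $U$, because $J$ is a unit on $U$.

Let $y$ be algebraic local coordinates at the generic point of the center. Then $v(\hat y_i)\ge0$, so the integer $v(\Jac\hat y)$ is nonnegative. If the center has codimension at least two, remove its singular locus and blow it up. The Jacobian of the blow-up vanishes on the new center, so this integer decreases. After finitely many steps the center is therefore a divisor $Z$ outside $U$, and $v$ is a multiple of the order along $Z$.

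Take a small disc transverse to $Z$ at a general point. The punctured disc lies in $U$. Every $h\in\cA$ is bounded near the puncture, and every $J(h)$ tends to zero there. By Lemma \ref{poles}(ii), there is a point of $M$ at which all $J(h)$ vanish. This contradicts Lemma \ref{poles}(i).
\end{proof}

\begin{lem}\label{derivation}
Let $\vartheta$ act on $\KK[[f]]$ through the coefficients of the expansion in $f$. Then $\|\vartheta F\|\le\|F\|$ for all $F\in\cB$.
\end{lem}
\begin{proof}
Let $\vartheta'$ be the action through the coefficients of the expansion in $z$. It does not increase the norm. The difference $\vartheta-\vartheta'$ is a $\KK$-linear derivation $\sum W_i\,\p/\p z^i$. It suffices to show that $\|W_i\|\le1$.

For $h\in\cA^n$ we have $\vartheta\hat h_l=0$, that is,
\[
\sum_iW_i\frac{\p\hat h_l}{\p z^i}=-\vartheta'\hat h_l.
\]
By Cramer's rule, $W_i\Jac\hat h$ lies in $\cB$ and has norm at most $\prod_l\|\hat h_l\|$. Lemma \ref{coprime} now gives $W_i\in T_\rho$. Hence $\|W_i\|_\rho\|\Jac\hat h\|_\rho\le\prod_l\|\hat h_l\|$. Let $\rho\to1$ and use \eqref{sharp}.
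\end{proof}

\begin{lem}\label{coordinates}
There are formal coordinates $\xi_1,\dots,\xi_n\in\C[[f]]$ and numbers $\lambda_i>1$ such that
\[
\Big\|\sum b_\alpha\xi^\alpha\Big\|=\sup|b_\alpha|\lambda^\alpha .
\]
Moreover $\xi$ maps $\DD$ bijectively onto $\{|\xi_i|<\lambda_i\}\subset\KK^n$.
\end{lem}
\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $\C[[f]]$, and let $V_l=\mathfrak m/\mathfrak m^l$. Give $V_l\otimes\KK$ the quotient norm, which is the largest absolute value of a $z$-coefficient of degree less than $l$. By Lemma \ref{derivation}, no $\vartheta$ increases it.

The balls about $0$ in $V_l$ are complex subspaces. Choose a basis $e_i$ adapted to the flag they form. We claim that
\[
\Big\|\sum c_ie_i\Big\|=\max|c_i|\,\|e_i\|\qquad\text{for all }c_i\in\KK.
\]
This holds for complex $c_i$ by construction. Otherwise, take a counterexample with the fewest terms. All its terms have the same norm. We may assume that one coefficient is $1$ and that each is a monomial $c\tau^q$. Then $\vartheta c_i$ is either zero or of the same absolute value as $c_i$. Applying $\vartheta$ would give a shorter counterexample unless all $\vartheta c_i$ vanish. So all $c_i$ are complex, a contradiction.

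Let $\pi:\KK\to\C$ take the coefficient of $\tau^0$ and then apply a $\C$-linear projection $\Bbbk\to\C$. By the claim, $1\otimes\pi$ does not increase norms. An element of $V_l$ has a lift to $V_{l+1}\otimes\KK$ of the same norm. Applying $1\otimes\pi$ gives such a lift in $V_{l+1}$.

Thus the basis $e_i$ of $V_2$ lifts to series $\xi_i\in\mathfrak m$ with $\|\xi_i\|=\|e_i\|=:\lambda_i$. We have $\lambda_i>1$ because $|dz_j(p)|_g\le Ce^{-4c_0j}$. The map with components $\tau^{\log\lambda_i}\xi_i$ has coefficients in the valuation ring of $\KK$, and by the claim its linear part is invertible over that ring. So its formal inverse also has coefficients in that ring. Both assertions follow.
\end{proof}

\begin{prop}\label{fastcase}
$M$ is biholomorphic to $\C^n$.
\end{prop}
\begin{proof}
By Lemma \ref{coordinates}, $\cB\cap\C[[\xi]]=\C[\xi]$. So for $h\in\cA$ we have $\hat h=P_h(\xi)$ with $P_h$ a complex polynomial. Write $\sigma=S\,d\xi_1\wedge\dots\wedge d\xi_n$ formally at $p$. Then $S\in\C[[\xi]]$ is a unit of $\cB$, so it is a nonzero constant. Hence
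\begin{equation}\label{jac}
\Jac P_h=S\,P_{J(h)}\qquad(h\in\cA^n).
\end{equation}

The injective homomorphism $h\mapsto P_h$ defines a morphism $\Xi$ from a dense Zariski open subset of $\C^n$ to $U$, with $h\circ\Xi=P_h$. Any $w\in\C^n$ is the center of a punctured disc in this subset. By Lemma \ref{poles}, there is a unique point $\Xi(w)\in M$ with $h(\Xi(w))=P_h(w)$ for all $h\in\cA$.

\emph{$\Xi$ is a local biholomorphism.} Let $h\in\cA^n$ be coordinates at $\Xi(w)$. The ring $\cA[J(h)^{-1}]$ is closed under the derivations $\p/\p h_i$. For $h'$ in this ring we have
\[
dP_{h'}=\sum_iP_{\p h'/\p h_i}\,dP_{h_i}.
\]
Iterating this identity shows that $P_{h'}$ and $h'\circ h^{-1}\circ P_h$ have the same Taylor series at $w$. As $\cA$ separates points, $\Xi=h^{-1}\circ P_h$ near $w$. Its Jacobian is nonzero by \eqref{jac}.

\emph{$\Xi$ is surjective.} Let $x\in M$. By Proposition \ref{shrink}(iii), $(z_j(x))_j$ is a point of $\DD$. By \eqref{transfer}, the equations $P_h=h(x)$, $h\in\cA$, have a common solution in $\KK^n$. By the Nullstellensatz they have one in $\C^n$.

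\emph{$\Xi$ is injective.} Suppose $\Xi(w)=x\in U$. Since $\lambda_i>1$, we have $w=\xi(w')$ with $w'\in\DD$. Put $x_j=\Phi_j(w'_j)$. By \eqref{transfer}, the sequence $h(x_j)-h(x)$ is zero in $\KK$ for every $h\in\cA$. Apply this to $f$ and to a function separating the finite fibre of $f$ through $x$. By Proposition \ref{affine}, the sequence $d(x_j,x)$ is zero in $\KK$. The maps $z_j$ are uniformly Lipschitz near $x$, so $w'=(z_j(x))_j$. Thus $x$ has only one preimage. Since $U$ is dense and $\Xi$ is open, $\Xi$ is injective.
\end{proof}

\section{Quadratic decay}

In this section we prove Theorem \ref{slow}. We write $r=d(p,\cdot)$ and $B_\rho=B(p,\rho)$. For nonnegative bisectional curvature, the first lemma is due to Liu \cite{L1}. See \cite{Wa} for a related dimension estimate under $\Ric\ge0$.

\begin{lem}\label{maxvol}
Under the hypotheses of Theorem \ref{slow}, each de Rham factor of the universal cover has maximal volume growth.
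\end{lem}
\begin{proof}
By \eqref{log} and volume doubling, $k(p,r)\le Cr^{-2}\log r$ for large $r$. The solution of the Poincar\'e--Lelong equation in \cite{NT3}, restated in \cite[Theorem 1.2]{NN}, then gives $u$ with $\ddb u=\Ric$ and $u\le C\log(2+r)$. Lift $u$ and restrict it to a nonflat irreducible factor, which we again call $M^n$. Then $u$ is not constant, and we may assume that $\max(u,0)$ is not constant.

By \cite[\S2]{NN}, for small positive times the heat flow of $\max(u,0)$ is plurisubharmonic, has logarithmic growth, and has a complex Hessian with parallel null space. It is not harmonic, by the Cheng--Yau estimate. So it is strictly plurisubharmonic. The $L^2$ estimate for $\bar\p$ and the mean value inequality now give holomorphic functions $f_1,\dots,f_n$ of polynomial growth which are coordinates at $p$.

The polynomials of degree at most $d$ in $f$ form a space of dimension $m\ge d^n/n!$. Its Gram determinant in $L^2(B_\rho)$ grows at most like $\rho^{Cdm}$. Hence for some arbitrarily large $\rho$ there is a subspace of dimension at least $m/2$ on which
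\[
\int_{B_{4\rho}}|h|^2\le e^\lambda\int_{B_\rho}|h|^2,\qquad\lambda=C_1d.
\]
Here $C_1\ge1$ is independent of $d$. Rescale so that $\rho=1$. For $h$ in this subspace, at least half of $\int_{B_4}|h|^2e^{-\lambda r^2}$ comes from $B_2$.

Laplacian comparison gives $\Delta w\ge-n\lambda w$ for $w=|h|^2e^{-\lambda r^2}$. By the mean value inequality, the weighted Bergman density of the subspace at $x\in B_2$ is at most $C/\Vol B(x,\e)$, where $\e=\lambda^{-1/2}$. Its integral over $B_2$ is at least $m/4$. Therefore
\begin{equation}\label{count}
\int_{B_2}\frac{\e^{2n}}{\Vol B(x,\e)}\,dV(x)\ge c,
\end{equation}
with $c>0$ independent of $d$. By volume comparison the integrand increases with $\e$, so \eqref{count} holds for all $\e\ge\lambda^{-1/2}$.

Let $d$ and $\rho$ tend to infinity, and pass to a limit space with renormalized measure $\nu$. There \eqref{count} holds on the ball of radius $3$ for every $\e>0$. Letting $\e\to0$, we find a set of positive measure on which $\nu(B(x,\e))\le C\e^{2n}$ for all $\e$. So the limit has Hausdorff dimension $2n$. By \cite[Theorem 3.1]{CC2} it is not collapsed.
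\end{proof}

For the rest of the section $M$ satisfies \eqref{N}, has maximal volume growth, and has dimension $n\ge2$.

\begin{lem}\label{charts}
For each $\rho\ge1$ there is an injective holomorphic map $z_\rho:B_\rho\to\C^n$ with $|z_\rho|\le Cr/\rho$ and $z_\rho(B_{\rho/4})\supset D(c)$. The constants are independent of $\rho$.
\end{lem}
\begin{proof}
By \cite[Theorem 1.2(II)]{LT}, every rescaling of $g$ starts a complete solution of \eqref{flow} on a fixed interval $[0,T]$ with $\Ric\ge-C$, $|Rm|\le C/t$ and injectivity radius at least $c\sqrt t$. Take a chart of fixed size at $p$ for $g(T)$, as in Section 2. Since $g(T)\le Cg(0)$, its inverse is defined and uniformly Lipschitz on a $g(0)$-ball of fixed radius. Also
\[
d_{g(0)}\le d_{g(t)}+C\sqrt t\le C(t)\,d_{g(T)}+C\sqrt t .
\]
Taking $t$ small gives the inclusion.
\end{proof}

We next prove a substitute for the three circle theorem. Let $\mu=n-\Delta r^2$, a nonnegative measure. For almost every $\rho$ we have $\mu(B_\rho)=-\frac12\rho^{2n+1}(\rho^{-2n}\Vol B_\rho)'$. Hence $\int r^{-2n}d\mu<\infty$, and so
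\begin{equation}\label{summable}
\int_1^\infty\delta(\rho)\frac{d\rho}\rho<\infty,\qquad\text{where}\quad\delta(\rho)=\rho^{-2}\int_{B_{9\rho}}r^{2-2n}d\mu .
\end{equation}

\begin{lem}\label{obstacle}
Rescale so that $\rho=1$. There is a function $\varphi$ on $B_3$, of class $W^{2,q}$ for all $q<\infty$, with $|\p\varphi|\le Cr$ and the following properties. Put $E=\ddb\varphi-g$, $\nu=-\tr E$ and $Z=\{\varphi\ne r^2\}$. Then $0\le\nu\le n$, $\nu=n$ on $Z$, and
\[
\int_{B_1}r^{-2}(\nu+|E|^2)\le C\delta .
\]
\end{lem}
\begin{proof}
Take a smooth domain $\Omega$ between $B_8$ and $B_9$. Let $\varphi$ be the largest subharmonic function on $\Omega$ with $\varphi\le r^2$. Then $\varphi\ge0$, $\varphi=r^2$ on $\p\Omega$, and $\varphi$ is harmonic on $Z$. The Lewy--Stampacchia inequality (see \cite{GM}) gives $0\le\Delta\varphi\le n$. The gradient estimate for the Poisson equation gives $|\p\varphi|\le Cr$ on $B_3$.

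The function $r^2-\varphi$ vanishes at $p$ and on $\p\Omega$, and its Laplacian is $\nu-\mu$. So $\int G\nu=\int G\,d\mu$, where $G$ is the Green function of $\Omega$ with pole $p$. We have $G\le Cr^{2-2n}$ by \cite{LY}, and $G\ge cr^{2-2n}$ on $B_3$ by Laplacian comparison. As $n\ge2$, it follows that $\int_{B_3}r^{-2}\nu\le C\delta$.

In Riemannian notation, Bochner's formula reads
\[
\tfrac12\Delta_{\mathbb R}(|\nabla\varphi|^2-4\varphi)\ge|\nabla^2\varphi-2g|^2-8\nu-4\langle\nabla\varphi,\nabla\nu\rangle .
\]
The function $|\nabla\varphi|^2-4\varphi$ is $O(r^2)$ and vanishes almost everywhere outside $Z$. For $a\le1$, integrate against a cutoff of $B_a$ in $B_{2a}$ with gradient $O(a^{-1})$ and Laplacian $O(a^{-2})$ \cite[Theorem 6.33]{CC1}. This gives $\int_{B_a}|E|^2\le C\int_{B_{2a}}\nu$. Multiply by $a^{-2}$ and sum over dyadic $a$.
\end{proof}

For holomorphic $h\ne0$ we use the following norm and Almgren type frequency:
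\[
Q_\rho(h)=\rho^{-2n-4}\int|h|^2(\rho^2-r^2)_+^2,\qquad N_\rho(h)=\frac{\int|\p h|^2(\rho^2-r^2)_+^3}{3\int|h|^2(\rho^2-r^2)_+^2}.
\]

\begin{lem}\label{frequency}
If $|h|^2+\rho^2|\p h|^2\le LQ_\rho(h)$ on $B_\rho$, then
\[
|\rho\,\p_\rho\log Q_\rho-2N_\rho|\le C_L\delta(\rho),\qquad\rho\,\p_\rho N_\rho\ge-C_L\delta(\rho).
\]
\end{lem}
\begin{proof}
Normalize so that $\rho=1$ and $Q_1(h)=1$, and write $\approx$ for equality up to $C_L\delta$. Put $w=(t-r^2)_+$, $I=\int|h|^2w^2$ and $H=\frac13\int|\p h|^2w^3$, so that $N=H/I$. Everything is evaluated at $t=1$, and primes on $I,H,N$ denote $t$-derivatives. In a unitary frame let $X^i=\varphi_{\bar i}$ and $Y^i=\overline{h_i}$. Put $\mathcal E=\int E(Y,\bar Y)w^3$.

By Lemma \ref{obstacle}, we may exchange $\p\varphi$ with $\p r^2$ and $\Delta\varphi$ with $n$ when the other factors are bounded. Integration by parts then gives
\[
H\approx\int\bar h\,Xh\,w^2,\qquad I'\approx(n+2)I+H,
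\]
\[
\int|Xh|^2w^2\approx\frac13\int\big(\bar X|\p h|^2+|\p h|^2\big)w^3+\frac{\mathcal E}3\approx H'-(n+2)H+\frac{\mathcal E}3 .
\]
The first assertion follows, and
\begin{equation}\label{Nprime}
N'\approx\int|Xh-Nh|^2w^2-\frac{\mathcal E}3 .
\end{equation}

Almost everywhere outside $Z$ we have $E=\ddb r^2-g$. There $E\le0$ on $X^\perp$. This is the comparison theorem of \cite{NZ}: for vectors orthogonal to $X$, the second variation formula involves only orthogonal bisectional curvature. In particular $E(X,\bar X)\ge-\nu r^2$ outside $Z$. Apply the comparison to $Y-r^{-2}\overline{Xh}\,X$, and use $|E|\le\nu+|E|^2$ on $Z$. Almost everywhere on $B_1$ we get
\begin{align*}
E(Y,\bar Y)&\le2r^{-2}\re\big(Xh\,E(Y,\bar X)\big)+C(\nu+|E|^2)\\
&\le3|Xh-Nh|^2+2Nr^{-2}\re E(hY,\bar X)+Cr^{-2}(\nu+|E|^2).
\end{align*}
By \eqref{Nprime}, it remains to show that $\re\int\chi E(hY,\bar X)\le C\delta$, where $\chi=w^3/r^2$.

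Put $F=(|h|^2-L)\chi$ and write $(\nabla F)^i=F_{\bar i}$. Then
\[
\chi\,hY=\nabla F-\kappa\nabla r^2,\qquad 0\le\kappa=(|h|^2-L)\frac{d\chi}{d(r^2)}\le Cr^{-4}.
\]
The second term contributes at most $C\int_{B_1} r^{-2}(\nu+|E|^2)$, by the lower bound for $E(X,\bar X)$. For the first we use the K\"ahler identity $\nabla_{\bar j}E_{j\bar i}=-\nu_{\bar i}$, which gives
\[
\int E(\nabla F,\bar X)=\int F(\nu-|E|^2)-\int\nu(\bar XF+F\Delta\varphi).
\]
Since $|F|+|\bar XF|\le Cr^{-2}$, this is $\approx0$. There is no boundary term at $p$ because $2n\ge4$.
\end{proof}

Put $\cD_\rho(h)=Q_\rho(h)/Q_{\rho/2}(h)$.

\begin{prop}\label{three}
Given $\Lambda\ge1$ and $0<\e\le1$, there is $\rho_0$ with the following property. If $h$ is holomorphic on $B_\rho$ and $\cD_\rho(h)\le\Lambda$, then $\cD_{\rho'}(h)\le e^\e\cD_\rho(h)$ for $\rho_0\le\rho'\le\rho/2$.
\end{prop}
\begin{proof}
Note that $a^{2n+4}Q_a$ increases with $a$. By the mean value and gradient estimates, Lemma \ref{frequency} applies at all radii in $[\rho/2,(1-\eta)\rho]$ with $L=L(\Lambda,\eta)$. With \eqref{summable} it gives
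\[
2N_{\rho/2}\log(2-2\eta)\le\log\cD_\rho+C\eta+o(1)\qquad(\rho\to\infty).
\]
Choosing $\eta$ small and then $\rho_0$ large, we get $4^{N_{\rho/2}}\le e^{\e/2}\cD_\rho$.

Suppose $\cD_{2a}\le2^{2n+6}\Lambda^2$ for all $a\in[a_0,\rho/2]$, where $a_0\ge\rho_0/2$. Then Lemma \ref{frequency} applies on this interval with $L=L(\Lambda)$. If $\rho_0$ is large, it gives
\[
Q_b\le e^\e\cD_\rho\,Q_a\qquad\text{for }a_0\le a\le b\le\min(2a,\rho/2).
\]
For $\rho/2\le b\le\rho$ we have $Q_b\le2^{2n+4}\Lambda Q_{\rho/2}$. So the supposed inequality is strict. By continuity it holds down to $a_0=\rho_0/2$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slow}]
By Lemma \ref{maxvol} and Remark \ref{reduction}, it suffices to show that our $M$ is $\C^n$. Let $\rho$ run over powers of $2$. Let $\lambda_1(\rho)\le\lambda_2(\rho)\le\cdots$ be the eigenvalues of $Q_\rho$ relative to $Q_{\rho/2}$ on the holomorphic functions on $B_\rho$ with $Q_\rho<\infty$. Testing with polynomials in $z_\rho$ shows that each $\lambda_k(\rho)$ is bounded. Put $\lambda_k=\liminf_{\rho\to\infty}\lambda_k(\rho)$.

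Take the spans of the first $k$ eigenfunctions along a sequence realizing $\lambda_k$, with bases orthonormal for a fixed $Q_{\rho_0}$. By Proposition \ref{three} they subconverge to a $k$-dimensional space of holomorphic functions on $M$, on which $\cD_\rho\le\lambda_k+o(1)$. Hence $\lambda_k(\rho)\to\lambda_k$. Moreover there are linearly independent functions $h_1,h_2,\dots$ with
\[
Q_{2^j}(h_k)\le\lambda_k^je^{o(j)} .
\]
By Lemma \ref{charts} and the Schwarz lemma, a nonzero function of growth $O(r^d)$ has order at most $d$ at $p$. So $\lambda_k\to\infty$, and $\lambda_k\ge4$ unless $h_k$ is constant.

Choose a large $m$ with $\lambda_{m+1}>\lambda_m$, and let $V$ be the span of $h_1,\dots,h_m$. By the min-max principle, the $k$-th eigenvalue of $Q_\rho$ relative to $Q_{\rho/2}$ on $V$ is at least $\lambda_k(\rho)$. Thus $\det Q_{2^j}|_V\ge(\lambda_1\cdots\lambda_m)^je^{-o(j)}$. Comparing with Hadamard's determinant inequality, we obtain two facts.
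\begin{enumerate}
\item[(a)] $Q_{2^j}(h_k)=\lambda_k^je^{o(j)}$. The functions $\tilde h_k=h_k/Q_{\rho/2}(h_k)^{1/2}$, $k\le m$, have Gram determinant at least $\rho^{-o(1)}$ for $Q_{\rho/2}$.
\item[(b)] Along a subsequence, the eigenvalues on $V$ tend to $\lambda_1,\dots,\lambda_m$. Since $\lambda_{m+1}>\lambda_m$, the $Q_{\rho/2}$-angle between $V$ and the span of the first $m$ eigenfunctions then tends to zero.
\end{enumerate}
The components of $z_\rho$ have $Q_\rho\le C$. By (b), their $Q_{\rho/2}$-distance from $V$ is at most $(C/\lambda_{m+1})^{1/2}+o(1)$. So if $m$ is large, there are $n$ elements of $V$ with bounded $Q_{\rho/2}$ whose Jacobian with respect to $z_\rho$ at $p$ has modulus at least $1/2$.

By (a), their coefficients in the basis $\tilde h_k$ are at most $\rho^{o(1)}$. Hence some $n$ of the $\tilde h_k$ have Jacobian at least $\rho^{-o(1)}$ at $p$. Passing to a subsequence, we may assume that their indices $k_1,\dots,k_n$ are fixed. These functions are uniformly bounded on $\{|z_\rho|<c\}$. So they are jointly injective on a set $\{|z_\rho|<\rho^{-o(1)}\}$, whose image contains a ball of radius $\rho^{-o(1)}$ about the image of $p$.

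These sets exhaust $M$ by Lemma \ref{charts}. The normalizing factors $Q_{\rho/2}(h_{k_i})^{1/2}$ are at least $\rho^{1-o(1)}$. Therefore $(h_{k_1},\dots,h_{k_n}):M\to\C^n$ is bijective.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Pass to the universal cover and replace $t$ by $t+1$. By Shi's estimates \cite{Sh}, every covariant derivative of the curvature is then bounded. By uniqueness \cite{CZ}, the flow respects the de Rham decomposition of $g=g(0)$. There is no compact factor: on such a factor $R$ would become positive, and the flow would become singular in finite time. By Remark \ref{reduction}, we may assume that $M$ is noncompact and irreducible with $n\ge2$.

If \eqref{fast} holds, Proposition \ref{fastcase} applies. Otherwise $s(t)\le C\log t$ for $t\ge2$. For fixed $t$, consider
\[
G=\int_0^t\log\frac{\det g}{\det g(\tau)}\,d\tau .
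\]
This function is bounded and nonnegative, and $G(p)\le ts(t)$. Since $\ddb G=g-g(t)-t\Ric(g)$, we have $-\Delta G\ge tR-n$. Hence
\[
ts(t)\ge G(p)-P_tG(p)\ge t\int_0^tP_aR(p)\,da-nt .
\]
The heat kernel lower bound of \cite{LY} gives $P_aR(p)\ge ck(p,\sqrt a)$. So \eqref{log} holds, and Theorem \ref{slow} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{static}]
We bound the curvature along the flow by the method of \cite{NT2}. Letting $r\to0$ in \eqref{decay} shows that $R$ is bounded, and so is $Rm$ by Remark \ref{reduction}. The heat kernel upper bound gives
\[
P_aR\le C(1+a)^{-\theta/2},\qquad|\nabla P_aR|\le Ca^{-1/2}(1+a)^{-\theta/2}.
\]
As $\theta>1$, the function $u_0=\int_0^\infty(P_aR(p)-P_aR)\,da$ is well defined and Lipschitz. The integral up to time $T$ has complex Hessian $\Ric-P_T\Ric$, and $0\le P_T\Ric\le(P_TR)g\to0$. So $\ddb u_0=\Ric$.

Let $g(t)$ be Shi's solution of \eqref{flow} on its maximal interval of existence, and put $u=u_0+\int_0^tR\,d\tau$. Then $\ddb u=\Ric(g(t))$, $u$ solves the heat equation of $g(t)$, and
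\[
\Big(\frac\p{\p t}-\Delta_{g(t)}\Big)\big(R+|\p u|^2\big)=-|u_{ij}|^2\le0 .
\]
By Shi's estimates, $R+|\p u|^2$ is bounded on compact time intervals. The maximum principle therefore bounds $R$ independently of $t$. By Remark \ref{reduction} the same is true of $Rm$. So the solution exists for all $t\ge0$ with uniformly bounded curvature, and Theorem \ref{main} applies.
\end{proof}

\end{document}
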